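\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
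\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}

\title{Zariski density on generalised Ch\^{a}telet surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $P(t)$ be a product of any given number of quadratic polynomials. We prove unconditionally that, for almost all choices of the factors, the surface $x^2-ay^2=P(t)$ has a Zariski dense set of rational points as soon as it is everywhere locally soluble.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a squarefree integer $a\neq 0,1$. Put $K=\QQ(\sqrt a)$ and write $\N_K(x,y)$ for the norm form attached to an integral basis of $K$. A separable polynomial $P(t)\in\ZZ[t]$ defines a \emph{generalised Ch\^{a}telet surface}
\begin{equation}\label{eq:X}
X:\quad \N_K(x,y)=P(t),
\end{equation}
which is fibred in conics over the $t$-line. It is expected that $X(\QQ)$ is Zariski dense whenever it is non-empty. We are concerned with this expectation when $\deg P$ is large.

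The picture is clear under Schinzel's hypothesis. The method of Colliot-Th\'el\`ene and Sansuc \cite{CTS82}, as developed in \cite{CTSD94}, then shows that rational points are dense in the Brauer--Manin set of a smooth proper model of $X$. Mitankin \cite{Mit18} carried the method over to integral points by an argument in the narrow class group of $K$.

Much less is known without the hypothesis. The case $\deg P\le 4$ was settled by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD87}. Conic bundles with a rational point and at most seven singular fibres are unirational, by work completed by Koll\'ar and Mella \cite{KM17}. In unbounded degree, Browning, Matthiesen and Skorobogatov \cite{BMS14} treat polynomials all of whose roots are rational, and Achenjang and Woo \cite{AW26} allow one imaginary quadratic factor in addition.

One can also let $P$ vary. Skorobogatov and Sofos \cite{SS23}, Browning, Sofos and Ter\"av\"ainen \cite{BST22}, and Frei and Sofos \cite{FS26} prove the Hasse principle for a positive proportion, or for $100\%$, of the members of such families. These arguments only examine values of $t$ whose height is bounded in terms of the height of $P$. They therefore exhibit finitely many soluble fibres on each surface, and leave Zariski density open. Our theorem establishes it for polynomials with arbitrarily many quadratic factors.

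Fix positive integers $d_1,\dots,d_n$ such that
\begin{equation}\label{eq:type}
d_1\le 3,\qquad d_2,\dots,d_n\le 2,\qquad d_1+\dots+d_n\ \text{is even}.
\end{equation}
Let $\cP(H)$ be the set of tuples $(F_1,\dots,F_n)$ of integral binary forms of these degrees with coefficients in $[-H,H]$. We put $F=F_1\cdots F_n$ and denote by $X_F$ the surface \eqref{eq:X} with $P(t)=F(t,1)$. Distances in $\PP^1(\QQ_\nu)$ are taken in the chordal metric.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $n$, with the following property. Let $S$ be a finite set of places of $\QQ$ and let $\delta>0$. Then all but $o(\#\cP(H))$ of the tuples in $\cP(H)$, as $H\to\infty$, satisfy
\[
\prod_\nu X_F(\QQ_\nu)\neq\emptyset\implies X_F(\QQ)\ \text{is Zariski dense in}\ X_F .
\]
More precisely, given such a tuple and any $(x_\nu,y_\nu,t_\nu)\in\prod_\nu X_F(\QQ_\nu)$, there are arbitrarily large $B$ for which at least $B^2(\log B)^{-C}$ coprime pairs $(u,v)\in[-B,B]^2$ have the following two properties: the point $u/v$ is within $\delta$ of $t_\nu$ for all $\nu\in S$, and $\N_K(x,y)=F(u,v)$ is soluble in integers $x,y$.
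\end{theorem}

Local solubility is automatic at every large prime modulo which $F$ does not vanish identically, so it holds for a positive proportion of the tuples. A thin subset of $\PP^1(\QQ)$ has $O(B)$ points of height at most $B$ \cite[\S9.7]{Ser97}. Thus the soluble fibres do not form a thin set, and in particular they are not accounted for by finitely many multisections of degree at least two.

Theorem~\ref{thm:main} falls short of removing Schinzel's hypothesis altogether. It concerns almost all polynomials of the types \eqref{eq:type}, and we cannot identify the exceptions. The exceptional set depends on $S$ and $\delta$, so weak approximation does not follow. The coordinates $x,y$ are integral, as in \cite{Mit18}, but $t$ is only rational.

The proof averages over a \emph{bounded} number of forms, which leaves us free to let $B\to\infty$ while the forms stay fixed. To state what this gives, let $\chi$ be the quadratic character of $K$. A \emph{window} consists of a positive integer $M$ divisible by $8a$ and by all primes up to $12n$, a vector $\w_0\in\ZZ^2$ which is primitive modulo $M$, and a closed square $\cB\subset[-1,1]^2$ of positive area. We attach to it the sets
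\[
\cA(B)=\{\w\in\ZZ^2\cap B\cB:\ \w\ \text{primitive},\ \w\equiv\w_0 \bmod M\}.
\]
An integral binary form $q$ is \emph{admissible} for the window if
\begin{itemize}
\item it is irreducible over $\QQ$, has no zero in $\cB$, and is non-zero modulo every $p\nmid M$;
\item there is an integer $c_q$, composed of primes dividing $M$, such that for all $B$ and all $\w\in\cA(B)$ the number $m_q(\w)=q(\w)/c_q$ is a positive integer coprime to $M$ with $\chi(m_q(\w))=1$.
\end{itemize}

\begin{proposition}\label{prop:main}
There are constants $J_0$ and $C$, depending only on $n$, with the following property. Fix a window. Let $\cQ_1,\dots,\cQ_n$ be sets of $J_0$ admissible forms each, no two of the $nJ_0$ forms being proportional. Suppose that the forms in $\cQ_1$ have degree at most $3$ and that all others have degree at most $2$. Then one can choose $q_i\in\cQ_i$ so that
\begin{equation}\label{eq:good}
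\#\{\w\in\cA(B):\ \text{each}\ m_{q_i}(\w)\ \text{is the norm of an ideal of}\ O_K\}\ge \frac{B^2}{(\log B)^{C}}
\end{equation}
holds for arbitrarily large $B$.
\end{proposition}

The closest earlier result is a theorem of McGrath \cite{McG22}, which finds a sum of two squares in each of several blocks of shifts $t+h$. His second moment argument builds on the work of Maynard \cite{May15} and of Banks, Freiberg and Maynard \cite{BFM16}, and it is our model.

For quadratic forms the second moment lies exactly at the limit of the level of distribution. The divisor sums attached to two such forms involve moduli up to $B^2$, while there are only about $B^2$ lattice points. Heath-Brown \cite{HB03} and La Bret\`eche and Tenenbaum \cite{BT13} overcame this difficulty on Ch\^{a}telet surfaces by exploiting cancellation among the divisors near the square root, an idea due to Hooley \cite{Hoo57}. Here the same has to be done while a large number of other forms are sifted up to a power of $B$, which itself uses up some of the level. We therefore run Hooley's argument on the boundedly many prime factors above $B^\veps$. The saving is a small power of $\veps$, and comes from the inequality $\sqrt2<3/2$.

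\subsection{An example}
The constants in Proposition~\ref{prop:main} do not depend on the forms. It can therefore be applied to families that are as sparse as one likes.

\begin{example}
Let $\mathcal C$ be any set of $R$ positive integers. Then the surface
\[
\N_K(x,y)=(t^2+c_1)\cdots(t^2+c_n)
\]
has Zariski dense rational points for all but $O_n(R^{n-\gamma})$ of the $n$-element subsets $\{c_1,\dots,c_n\}$ of $\mathcal C$, where $\gamma>0$ depends only on $n$. To see this take a window with $\w_0=(1,0)$ and $\cB=[1/2,1]^2$. The forms $u^2+cv^2$ are admissible with $c_q=1$. Their values on $\cA(B)$ are positive and are squares in $\QQ_p$ for $p\mid M$. By the Hasse norm theorem such a value is a norm from $K$ once it is the norm of an ideal. Proposition~\ref{prop:main} thus shows that the hypergraph of exceptional subsets contains no complete $n$-partite hypergraph with parts of size $J_0$. By a theorem of Erd\H{o}s \cite{Erd64} it has $O_n(R^{n-\gamma})$ edges, with $\gamma=J_0^{1-n}$.
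\end{example}

\subsection*{Structure}
Section~\ref{sec:conics} contains two lemmas on conics. In section~\ref{sec:sieve} we set up a sieve for many forms at once, and in section~\ref{sec:moments} we use it to compute two moments. Proposition~\ref{prop:main} is deduced in section~\ref{sec:prop} and Theorem~\ref{thm:main} in section~\ref{sec:thm}.

\subsection*{Notation}
The letter $p$ denotes a prime and $\nu$ a place of $\QQ$. The words \emph{split} and \emph{inert} refer to $K$. We write $(\cdot,\cdot)_\nu$ for the Hilbert symbol and $\|\cdot\|_\nu$ for the maximum norm on $\QQ_\nu^2$. The functions $\omega$ and $\tau$ count prime divisors and divisors. We put $r=1*\chi$, the number of ideals of $O_K$ of given norm, and $\psi(d)=\#\PP^1(\ZZ/d\ZZ)=d\prod_{p\mid d}(1+1/p)$.

\section{Local and integral points on conics}\label{sec:conics}
The first lemma is a form of \cite[Prop.~1.2]{Mit18}, whose use is there credited to Heath-Brown. We include the short proof.

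\begin{lemma}\label{lem:class}
Let $m\neq0$ be an integer which is a norm from $K$. Suppose that every narrow ideal class of $K$ contains a prime ideal above a split prime dividing $m$, these rational primes being distinct for distinct classes. Then $m$ is the norm of an element of $O_K$.
\end{lemma}

\begin{proof}
Let $m$ be the norm of $\alpha\in K$. Inert primes divide $m$ to even powers, so there is an integral ideal $\mathfrak a$ of norm $|m|$. We may take it divisible by all the given prime ideals. The fractional ideal $\alpha^{-1}\mathfrak a$ has norm $1$, so it equals $\mathfrak b/\overline{\mathfrak b}$ for some $\mathfrak b$. Let $\mathfrak p$ be the given prime in the narrow class of $\mathfrak b$. Then the integral ideal $\mathfrak a\overline{\mathfrak p}/\mathfrak p$ is generated by $\alpha\gamma$ for some $\gamma\in K$ of norm $1$, and $\alpha\gamma$ is the required element.
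\end{proof}

The second lemma moves a local point away from the singular fibres, uniformly in the surface.

\begin{lemma}\label{lem:local}
Fix a place $\nu$, an even degree, and $\delta,\kappa>0$. There is $\kappa'>0$ with the following property. Let $F$ be a binary form of that degree over $\QQ_\nu$, with coefficients of absolute value at most $1$ and with $|\disc F|_\nu\ge\kappa$. Let $\|\w\|_\nu=1$, and suppose that $F(\w)=0$ or $(a,F(\w))_\nu=1$. Then there is $\w'$ with $\|\w'\|_\nu=1$, at distance less than $\delta$ from $\w$ in $\PP^1(\QQ_\nu)$, such that $|F(\w')|_\nu\ge\kappa'$ and $(a,F(\w'))_\nu=1$.
\end{lemma}

\begin{proof}
The pairs $(F,\w)$ in question form a compact set. If $F(\w)\neq0$, take $\w'=\w$. If $F(\w)=0$, the zero is simple, so $F$ takes non-zero square values arbitrarily close to $\w$, and we take $\w'$ among these points. In both cases one choice of $\w'$ and $\kappa'$ serves for a whole neighbourhood of $(F,\w)$. Compactness finishes the proof.
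\end{proof}

\section{A sieve for many forms}\label{sec:sieve}
In this section and the next, $\veps>0$ is smaller than a suitable absolute constant, and $J$ is an integer which is large in terms of $n$ and $\veps$. We fix a window and a set $\cF$ of at most $nJ$ pairwise non-proportional admissible forms of degree at most $3$. We assume that
\begin{itemize}
\item no member of $\cF$ is a quadratic form that splits over $K$;
\item $M$ is divisible by all primes up to $12nJ$, and by all primes dividing the discriminant of a member of $\cF$ or the resultant of two members.
\end{itemize}
Then $B\to\infty$, with everything else fixed. Terms $o(1)$ refer to this limit. Implied constants are absolute, except that $\ll_*$ and $O_*$ allow dependence on everything but $B$. Put
\[
L=\log(1/\veps),\qquad \eta=J^{-3/2},\qquad z_0=B^{\eta},\qquad z_1=B^{\veps},\qquad z_2=B^{1/L^5},
\]
so that $z_0<z_1<z_2$.

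For $d$ coprime to $M$ let $\rho_q(d)$ be the number of zeros of $q$ in $\PP^1(\ZZ/d\ZZ)$. This function is multiplicative, and $\rho_q(p^k)=\rho_q(p)\le3$. The field generated by a root of $q$ does not contain $K$. The prime ideal theorem for this field and for its compositum with $K$ gives
\begin{equation}\label{eq:mertens}
\sum_{Z<p\le Z'}\frac{\rho_q(p)}{p}=\log\frac{\log Z'}{\log Z}+o(1),\qquad
\sum_{Z<p\le Z'}\frac{\chi(p)\rho_q(p)}{p}=o(1),
\end{equation}
uniformly for $z_0\le Z\le Z'$.

We compare $\cA=\cA(B)$ with a probabilistic model, in which independent uniformly distributed points of $\PP^1(\ZZ_p)$ are chosen for all $p\nmid M$. Divisibility conditions on the $m_q$ make sense in the model, and we write $\bP$ for their probability. Thus $\bP(d\mid m_q)=\rho_q(d)/\psi(d)$. No prime divides two of the $m_q$, either in the model or on $\cA$.

The following level of distribution is of a standard kind; compare \cite{Dan99}.

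\begin{lemma}\label{lem:level}
Fix $\beta>0$. For a tuple $\dd=(d_q)_{q\in\cF}$ of positive integers coprime to $M$, let $\mathcal D(\dd)$ be the event that $d_q\mid m_q$ for all $q$. Then
\[
\sum_{\dd}\bigl|\#(\cA\cap\mathcal D(\dd))-\bP(\mathcal D(\dd))\,\#\cA\bigr|\le B^{2-\beta/2+o(1)},
\]
where the sum is restricted by $\prod_q d_q\le B^{2-\beta}$, and by $d_q\le B^{1-\beta}$ for linear $q$.
\end{lemma}

\begin{proof}
Both terms vanish unless the $d_q$ are pairwise coprime. In that case put $d=\prod d_q$. The event says that $\w$ reduces to one of at most $3^{\omega(d)}$ points $\xi\in\PP^1(\ZZ/d\ZZ)$. A primitive $\w$ reduces to $\xi$ if and only if it lies in the lattice
$\Lambda_\xi=\{\w:\det(\w,\xi)\equiv0\bmod d\}$, which has index $d$. Let $\lambda_\xi\ll\sqrt d$ be the length of a shortest non-zero vector of $\Lambda_\xi$.

We detect primitivity by M\"obius inversion over $g\le B$ coprime to $M$. The lattice $\Lambda_\xi\cap g\ZZ^2$ has index $g^2d/(d,g)$, and its non-zero vectors have length at least $g\lambda_\xi/(d,g)$. The number of its points in $B\cB$ that are congruent to $\w_0$ modulo $M$ is therefore
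\[
\frac{B^2\vol(\cB)\,(d,g)}{M^2g^2d}+O_*\Bigl(\frac{B\,(d,g)}{g\lambda_\xi}\Bigr).
\]
No term $O(1)$ is needed here. Indeed, if the shortest vector is longer than $2B$, then there are no such points and the main term is absorbed by the error. We sum over $g$ and complete the sum of the main terms. This shows that the number of $\w\in\cA$ reducing to $\xi$ is
\[
\frac{B^2\vol(\cB)}{M^2\psi(d)}\prod_{p\nmid M}\Bigl(1-\frac1{p^2}\Bigr)+O_*\Bigl(\frac{\tau(d)B\log B}{\lambda_\xi}\Bigr).
\]
By the case $d=1$ we may replace the main term by $\#\cA/\psi(d)$.

It remains to sum $1/\lambda_\xi$ over all $(\dd,\xi)$. A shortest vector $\w_1$ of $\Lambda_\xi$ has length $O(B^{1-\beta/2})$ and satisfies $d_q\mid q(\w_1)$ for all $q$. If no form vanishes at $\w_1$, then $\w_1$ arises from at most $B^{o(1)}$ pairs $(\dd,\xi)$. These contribute at most $B^{1-\beta/2+o(1)}$. Otherwise exactly one form vanishes at $\w_1$, and it is linear. Then $\w_1$ lies on one of finitely many lines and arises from at most $B^{1-\beta+o(1)}$ pairs. These contribute at most $B^{1-\beta+o(1)}$.
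\end{proof}

Let $\cS$ be the set of $\w\in\cA$ for which no inert prime $p\le z_0$ divides any of the $m_q(\w)$, $q\in\cF$. We write $\Pr$ and $\EE$ for probability and expectation with respect to a uniformly chosen $\w\in\cS$. We write $\bP^*$ for the model conditioned on the corresponding event.

\begin{lemma}\label{lem:sieve}
We have $\#\cS\gg_* B^2(\log B)^{-nJ/2}$. Moreover, fix $\beta\ge\veps/12$, and let $Z\ge z_1$ be such that $\sigma=\beta\log B/\log Z$ is at least $1/12$. Let $q\neq q'$ be in $\cF$. Let $(d,d')$ run over pairs of positive integers which are coprime to $M$, have no inert prime factor up to $z_0$, and satisfy
\[
dd'\le B^{2-\beta},\qquad d\le B^{\deg q-\beta},\qquad d'\le B^{\deg q'-\beta}.
\]
For each pair let $\cE$ be the event that $d\mid m_q$, that $d'\mid m_{q'}$, and that $m_q/d$ and $m_{q'}/d'$ have no prime factor in two respective prescribed sets of primes up to $Z$. Then
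\[
\Pr(\cE)=\bigl(1+O(e^{-\sigma/4}+e^{-J})\bigr)\bP^*(\cE)+R(d,d'),\qquad \sum_{d,d'}|R(d,d')|=o(1).
\]
\end{lemma}

\begin{proof}
We use the fundamental lemma in the following form \cite[Lem.~6.8]{FI10}. Suppose that a density function $g$ satisfies $\prod_{w\le p<z}(1-g(p))^{-1}\le A(\log z/\log w)^{k}$ for $2\le w<z$, and let $s\ge 9k+1$. Then there are upper and lower bound sieve weights of level $z^s$, bounded by $1$, whose main terms equal $\prod_{p<z}(1-g(p))$ with relative error at most $e^{9k-s}A^{10}$.

Restrict to those $\w\in\cA$ with $d\mid m_q$ and $d'\mid m_{q'}$. Membership of $\cS\cap\cE$ excludes, for each $p\le Z$, a disjoint union of at most $nJ$ further divisibility conditions. In the model the excluded events are independent. Their probabilities satisfy $g(p)\le 3nJ/p\le1/4$ for $p\le z_0$, and $g(p)\le 6/p$ for $p>z_0$.

We sift these two ranges separately, each with level $B^{\beta/4}$. In the first range we may take $k=4nJ$, $A=e^{O(nJ)}$ and $s\gg\veps J^{3/2}$. As $J$ is large, the relative error is at most $e^{-J}$. In the second range we may take $k=8$ and $A=O(1)$, so the relative error is $O(e^{-\sigma/4})$ if $\sigma\ge300$. For smaller $\sigma$ only an upper bound is being claimed. It follows on sifting up to $Z^{1/10000}$ instead, which changes the product by a bounded factor.

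Let $\Theta_1^\pm$ and $\Theta_2^\pm$ be the resulting majorants and minorants. The indicator of the sifted set lies between $\Theta_1^-\Theta_2^++\Theta_1^+\Theta_2^--\Theta_1^+\Theta_2^+$ and $\Theta_1^+\Theta_2^+$. On expanding these we meet events $\mathcal D(\dd)$ covered by Lemma~\ref{lem:level} with $\beta/2$ in place of $\beta$. Each occurs at most $B^{o(1)}$ times, even after summation over $d$ and $d'$. Hence
\[
\#(\cS\cap\cE)=\bigl(1+O(e^{-\sigma/4}+e^{-J})\bigr)\bP(\cS\cap\cE)\,\#\cA,
\]
up to remainders whose absolute values sum to at most $B^{2-\beta/4+o(1)}$.

The first sieve alone gives $\#\cS=(1+O(e^{-J}))\bP(\cS)\#\cA$. By the prime ideal theorem the function $\rho_q(p)\one_{\chi(p)=-1}$ has mean value $1/2$, and $\bP(\cS)\gg_*(\log B)^{-nJ/2}$. Both assertions follow.
\end{proof}

\section{Two moment estimates}\label{sec:moments}
For $q\in\cF$ write $m_q=s_q\ell_q$, where $s_q$ is composed of primes up to $z_1$ and $\ell_q$ of larger primes. Put
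\[
\theta=\veps L^2,\qquad V=(\eta/\veps)^{1/2}.
\]
Let $\cE_q$ be the event that $s_q\le B^{\theta/2}$ and that all prime factors of $s_q$ split. We work with the weights
\[
f_q=\frac{\one_{\cE_q}\,r(\ell_q)}{2V}.
\]
If $f_q>0$, then $m_q$ is the norm of an ideal. Since $\ell_q$ has at most $4/\veps$ prime factors, counted with multiplicity, we have
\begin{equation}\label{eq:sup}
0\le f_q\le 2^{4/\veps}V^{-1}\one_{\cE_q}\le 2^{4/\veps}J^{3/4}.
\end{equation}
The purpose of this section is to prove the following result.

\begin{proposition}\label{prop:moments}
For large $B$ we have $\EE f_q=1+O(L^{-2})$ for every $q\in\cF$. If $q\neq q'$ both have degree at most $2$, then also $\EE f_qf_{q'}=1+O(L^{-2})$.
\end{proposition}

All the random variables below are bounded independently of $B$. We may therefore ignore events of probability $o(1)$, as well as the remainders in Lemma~\ref{lem:sieve}.

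\subsection{The main terms}
In the model, the expected logarithm of the split part of $s_q$ is $O(\veps\log B)$. By Markov's inequality this part exceeds $B^{\theta/2}$ with probability $O(L^{-2})$. By \eqref{eq:mertens}, the probability that $m_q$ has no inert prime factor in $(z_0,z_1]$ is $V+o(1)$, and for two forms it is $V^2+o(1)$. Hence
\begin{equation}\label{eq:Eq}
\bP^*(\cE_q)=V\bigl(1+O(L^{-2})\bigr),\qquad \bP^*(\cE_q\cap\cE_{q'})=V^2\bigl(1+O(L^{-2})\bigr).
\end{equation}

In what follows, divisors $k$ and $k'$ always have all their prime factors above $z_1$. Uniformly for $1\le U\le B^2$ we have
\begin{equation}\label{eq:rough}
\sum_{k\le U}\frac{\rho_q(k)}{\psi(k)}\ll\frac1\veps,\qquad
\sum_{k\le U}\frac{\chi(k)\rho_q(k)}{\psi(k)}=1+o(1).
\end{equation}
The first bound follows from \eqref{eq:mertens} on passing to an Euler product. In the second sum the non-squarefree $k$ contribute $o(1)$. So do the squarefree $k>1$, as one sees by summing first over the largest prime factor and using \eqref{eq:mertens}.

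Put $Y_q=B^{\deg q}$. There is a constant $A\ll_*1$ such that $1/A\le m_q/Y_q\le A$ on $\cA$. On $\cE_q$ we define three thresholds
\[
T_q=Y_q^{1/2}B^{-\theta}\ <\ U_q=(Y_q/s_q)^{1/2}\ <\ T_q^*=\frac{Y_q}{s_qT_q}\ \le\ T_qB^{2\theta}.
\]
With probability $1-o(1)$, either $\cE_q$ fails or no divisor of $\ell_q$ lies within a factor $A$ of a threshold. To see this, fix the value of $s_q$ and the divisor $k$, and apply Lemma~\ref{lem:sieve} with $d=s_qk$, $d'=1$, $Z=z_1$ and $\beta=\theta/4$. The sum of $\rho_q(k)/\psi(k)$ over each of the three ranges is $O_*(1/\log B)$, because only $O(x/\log z_1)$ integers up to $x\ge z_1$ are free of primes up to $z_1$.

On $\cE_q$ we have $\chi(\ell_q)=1$, so that $\chi(k)=\chi(\ell_q/k)$ for $k\mid\ell_q$. Outside the negligible event just described it follows that
\begin{equation}\label{eq:hyperbola}
f_q=\frac{\one_{\cE_q}}{V}\sum_{\substack{k\mid\ell_q\\k\le U_q}}\chi(k)=f_q^\sharp+\frac{\one_{\cE_q}\,b_q}{V},
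\qquad\text{where}\quad b_q=\sum_{\substack{k\mid\ell_q\\T_q<k\le U_q}}\chi(k)
\end{equation}
and $f_q^\sharp$ denotes the contribution of $k\le T_q$.

\begin{lemma}\label{lem:mainterm}
We have $\EE f_q=1+O(L^{-2})$. If $q\neq q'$ have degree at most $2$, then $\EE f_q^\sharp f_{q'}=1+O(L^{-2})$.
\end{lemma}

\begin{proof}
We begin with the second assertion. By \eqref{eq:hyperbola},
\[
\EE f_q^\sharp f_{q'}=V^{-2}\sum_{s,s'}\ \sum_{k\le T_q}\ \sum_{k'\le (Y_{q'}/s')^{1/2}}\chi(kk')\Pr\bigl(s_q=s,\ s_{q'}=s',\ k\mid m_q,\ k'\mid m_{q'}\bigr)+o(1).
\]
Here $s$ and $s'$ run over the values permitted by $\cE_q$ and $\cE_{q'}$. We have $sk\le B^{1-\theta/2}$ and $s'k'\le B^{1+\theta/4}$, and for a linear form the corresponding product is at most $B^{2/3}$. So Lemma~\ref{lem:sieve} applies with $d=sk$, $d'=s'k'$, $Z=z_1$ and $\beta=\theta/4$. Then $\sigma=L^2/4$, and as $J$ is large the relative error is $O(e^{-L^2/16})$.

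For coprime $k,k'$ the probability in the model is
\[
\bP^*(s_q=s,\ s_{q'}=s')\,\frac{\rho_q(k)\rho_{q'}(k')}{\psi(k)\psi(k')},
\]
and otherwise it is zero. A common factor of $k$ and $k'$ exceeds $z_1$, so coprimality can be dropped at a cost $o(1)$. Now \eqref{eq:Eq} and \eqref{eq:rough} give
\[
\EE f_q^\sharp f_{q'}=1+O\bigl(L^{-2}+\veps^{-2}e^{-L^2/16}\bigr)=1+O(L^{-2}).
\]
The first assertion follows from the same computation with a single form. The modulus is then at most $B^{(\deg q)/2+\theta/4}$, which is permitted even when $q$ is cubic.
\end{proof}

\subsection{Divisors near the square root}
For the rest of the section $q\neq q'$ have degree at most $2$. In view of \eqref{eq:hyperbola} and Lemma~\ref{lem:mainterm}, Proposition~\ref{prop:moments} will follow from the estimate
\begin{equation}\label{eq:middle}
V^{-1}\,\EE\bigl(\one_{\cE_q}|b_q|\,f_{q'}\bigr)\ll\veps^{1/20}.
\end{equation}

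The form $q$ takes any given non-zero value at most $B^{2+o(1)}/Y_q$ times on $[-B,B]^2$. So only $B^{2+o(1)}/z_1$ points $\w$ have $\ell_q$ non-squarefree, and we may assume that $\ell_q$ and $\ell_{q'}$ are squarefree. On $\cE_q$ write
\[
\ell_q=p_1\cdots p_j\,p_*,\qquad p_1<\dots<p_j<p_*,
\]
so that $j+1\le3/\veps$. In the definition of $b_q$ we replace each divisor $k$ that is a multiple of $p_*$ by $\ell_q/k$. As no divisor lies near a threshold, this gives
\begin{equation}\label{eq:b}
b_q=b(s_q;p_1,\dots,p_j)=\sum_{\substack{I\subset\{1,\dots,j\}\\ T_q<p_I\le T_q^*}}\chi(p_I),\qquad p_I=\prod_{i\in I}p_i .
\end{equation}
The largest prime no longer appears, so it can be left to an upper bound sieve.

Let $h_0$ be $V^{-1}$ times the indicator of the event that $m_{q'}$ has no inert prime factor up to $z_1$. Let $\ell'$ be the part of $m_{q'}$ composed of primes in $(z_1,z_2]$. Put $h_1=r(\ell')h_0$ if $\ell'$ is squarefree with $\omega(\ell')\le L^2$, and $h_1=0$ otherwise.

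\begin{lemma}\label{lem:pattern}
Let $s$ be a value permitted by $\cE_q$, and let $z_1<p_1<\dots<p_j$. Let $\cG$ be the event that $s_q=s$ and $\ell_q=p_1\cdots p_jp_*$ for some prime $p_*$ exceeding all the $p_i$. Suppose that $h=h_0$, or that $h=h_1$ and $j+1\le L^2$. Then
\[
\EE(\one_{\cG}h)\ll \veps(j+1)\,\bP^*(s_q=s)\prod_{i=1}^j\frac{\rho_q(p_i)}{p_i},
\]
apart from remainders whose sum over all $s,j,p_1,\dots,p_j$ is $o(1)$.
\end{lemma}

\begin{proof}
We may suppose that $\cG$ is non-empty. Then $j+1\le3/\veps$, and on $\cG$ we have $p_*\ge\ell_q^{1/(j+1)}>B^{1/(2j+2)}$. So $d=sp_1\cdots p_j$ is at most $Y_qB^{-1/(3j+3)}$, and $m_q/d$ has no prime factor up to
\[
Z=\max\bigl(z_1,B^{1/(2j+2)}\bigr).
\]
If $h=h_0$, we take $d'=1$ and sift $m_{q'}$ by the inert primes up to $z_1$. If $h=h_1$, we let $d'$ run over the values of $\ell'$, and we sift $m_{q'}/d'$ by the primes in $(z_1,z_2]$ as well. In this case $z_2\le Z$ and $d'\le B^{1/L^3}\le B^{1/(12j+12)}$. In both cases Lemma~\ref{lem:sieve} applies with $\beta=1/(4j+4)$, since then $\beta\ge\veps/12$ and $\sigma\ge1/12$.

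It remains to compute in the model. By \eqref{eq:mertens} the conditions on $m_q$ have probability
\[
\ll\frac{\log z_1}{\log Z}\,\bP^*(s_q=s)\prod_{i=1}^j\frac{\rho_q(p_i)}{p_i},
\]
and $\log z_1/\log Z\le\veps(2j+2)$. Under $\bP^*$ the conditions on $m_{q'}$ only involve primes above $z_0$. The joint probability is therefore at most $1+o(1)$ times the product of the two probabilities. Finally, the mean of $h_0$ in the model is $1+o(1)$. The mean of $h_1$ is at most this multiplied by
\[
\prod_{z_1<p\le z_2}\Bigl(1+\frac{\chi(p)\rho_{q'}(p)}{p+1}\Bigr)=1+o(1).\qedhere
\]
\end{proof}

We now prove \eqref{eq:middle}. By \eqref{eq:mertens} we have
\[
\mu=\sum_{z_1<p\le B^3}\frac{\rho_q(p)}p=L+O(1),\qquad \mu_2=\sum_{z_2<p\le B^3}\frac{\rho_q(p)}p\ll\log L,
\]
and likewise for $q'$. Let $\omega_2$ count prime factors above $z_2$. Call $\ell$ \emph{typical} if $\omega(\ell)\le L^2$ and $\omega_2(\ell)\le L/100$.

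We first dispose of the atypical values. Let $\lambda,\lambda_2\ge1$. We sum Lemma~\ref{lem:pattern} with $h=h_0$, using \eqref{eq:Eq} and $\veps(j+1)\le3$, to obtain
\[
V^{-2}\,\EE\bigl(\one_{\cE_q\cap\cE_{q'}}\lambda^{\omega(\ell_q)}\lambda_2^{\omega_2(\ell_q)}\bigr)\ll\lambda\lambda_2\exp(\lambda\mu+\lambda\lambda_2\mu_2).
\]
The indicator of the atypical numbers is at most $2^{\omega-L^2}+(\sqrt L)^{\omega_2-L/100}$. Taking $(\lambda,\lambda_2)=(4,1)$, $(8,1)$ and $(4,\sqrt L)$ in turn, we find that
\[
V^{-2}\,\EE\bigl(\one_{\cE_q\cap\cE_{q'}}\tau(\ell_q)^2\bigr)\ll\veps^{-4},\qquad
V^{-2}\,\EE\bigl(\one_{\cE_q\cap\cE_{q'}}\tau(\ell_q)^2\,\one_{\ell_q\ \text{atypical}}\bigr)\ll\veps^{6}.
\]
The same bounds hold with $q$ and $q'$ exchanged. We have $|b_q|\le\tau(\ell_q)$ and $r(\ell_{q'})\le\tau(\ell_{q'})$. By the Cauchy--Schwarz inequality, the points where $\ell_q$ or $\ell_{q'}$ is atypical contribute $O(\veps)$ to \eqref{eq:middle}.

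If $\ell_{q'}$ is typical, then $f_{q'}\le2^{L/100}h_1$. By \eqref{eq:b} and Lemma~\ref{lem:pattern}, the remaining contribution to \eqref{eq:middle} is
\begin{equation}\label{eq:typical}
\ll 2^{L/100}\,\veps L^2\sum_{j<L^2}\frac1{j!}\,\max_s\sum_{z_1<p_1,\dots,p_j\le B^3}|b(s;p_1,\dots,p_j)|\prod_{i=1}^j\frac{\rho_q(p_i)}{p_i}+o(1).
\end{equation}
Here we have used positivity to let the $p_i$ run independently.

Consider the inner sum with $b^2$ in place of $|b|$, and expand it as a sum over pairs of subsets $I,I'$. If $I\neq I'$, choose an index $i$ lying in exactly one of them and fix the other primes. Then $p_i$ runs over an interval with the weight $\chi(p_i)\rho_q(p_i)/p_i$. By \eqref{eq:mertens} such pairs contribute $o(1)$, uniformly in $s$.

If $I=I'$, the largest of the $p_i$ with $i\in I$ exceeds $T_q^{1/j}\ge B^{1/(3j)}$. Once its index and the other primes are fixed, it lies in an interval whose endpoints have ratio at most $B^{2\theta}$. The sum over this prime is then $O(j\theta)$ by \eqref{eq:mertens}. There are $2^j$ subsets $I$, so the sum with $b^2$ is $O(j^2\theta\,2^j\mu^j)$.

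By the Cauchy--Schwarz inequality the inner sum in \eqref{eq:typical} is $O(j\theta^{1/2}(\sqrt2\mu)^j)$. The whole expression is therefore
\[
\ll 2^{L/100}\,\veps L^4\,\theta^{1/2}e^{\sqrt2\mu}\ll L^5\,\veps^{3/2-\sqrt2-(\log2)/100}.
\]
The last exponent exceeds $0.078$. This proves \eqref{eq:middle}, and with it Proposition~\ref{prop:moments}.
\qed

\section{Proof of Proposition~\ref{prop:main}}\label{sec:prop}
Let $J$ be a large integer depending only on $n$, to be chosen below. We first shrink the window and the sets $\cQ_i$ so that the assumptions of section~\ref{sec:sieve} hold.

For each prime $p\le12nJ_0$ not dividing $M$, choose a point of $\PP^1(\FF_p)$ at random. Such primes exceed $12n$, and a product $q_1\cdots q_n$ with $q_i\in\cQ_i$ has at most $3n$ zeros in $\PP^1(\FF_p)$. So it vanishes at none of the chosen points with probability $\gg_n(\log J_0)^{-3n}$. For some choice of the points, at least this proportion of all the products survives. Then each $\cQ_i$ contains $\gg_n J_0(\log J_0)^{-3n}$ forms vanishing at none of the points. Taking $J_0$ large, we keep exactly $J$ such forms in each $\cQ_i$.

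For each larger prime $p\nmid M$ dividing a discriminant or a resultant of the remaining forms, choose a point of $\PP^1(\FF_p)$ at which none of them vanishes. This is possible because $p>3nJ$. We multiply $M$ by all the primes considered and lift $\w_0$ so that it reduces to the chosen points. The remaining forms are admissible for the new window.

If some $\cQ_i$ contains a quadratic form $q$ that splits over $K$, then $m_q$ never has an inert prime factor. We choose $q_i=q$ and disregard this index from now on. Let $\cF$ be the union of the other sets $\cQ_i$. It satisfies the assumptions of section~\ref{sec:sieve}. The set $\cS$ depends on $J$ but not on $\veps$, so we may use different values of $\veps$ for different $i$. Put
\[
\Phi_i=\frac1J\sum_{q\in\cQ_i}f_q .
\]

For $i=1$ we take $\veps$ to be an absolute constant $\veps_1$, small enough that Proposition~\ref{prop:moments} gives $1/2\le\EE f_q\le2$. Lemma~\ref{lem:sieve} with $d=d'=1$ gives $\Pr(\cE_q\cap\cE_{q'})\ll V^2$ for $q\neq q'$. By \eqref{eq:sup} it follows that
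\[
\EE\Phi_1^2\ll 2^{8/\veps_1}+2^{4/\veps_1}J^{-1/4}\ll1 .
\]
The Cauchy--Schwarz inequality now yields $\Pr(\Phi_1>0)\ge c$ for an absolute constant $c>0$.

For $i\ge2$, Proposition~\ref{prop:moments} and \eqref{eq:sup} give
\[
\Pr(\Phi_i=0)\le\EE(\Phi_i-1)^2\ll L^{-2}+2^{4/\veps}J^{-1/4}.
\]
We choose $\veps$ and then $J$, both in terms of $n$ alone, so that this probability is at most $c/2n$ and $J$ is large enough for both $\veps_1$ and $\veps$.

Thus, for every large $B$, all the $\Phi_i$ are positive on a proportion at least $c/2$ of $\cS$. At each such point there is a choice of $q_i\in\cQ_i$ for which every $m_{q_i}$ is the norm of an ideal. There are at most $J^n$ choices. So one of them works for at least $cJ^{-n}\#\cS/2$ points, for arbitrarily large $B$. By Lemma~\ref{lem:sieve} this proves \eqref{eq:good} with $C=nJ$.
\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:thm}
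We say that a tuple $(F_1,\dots,F_n)$ \emph{fails} for a window if every $F_i$ is admissible for it, but \eqref{eq:good} with $q_i=F_i$ is false for all large $B$.

\begin{lemma}\label{lem:fail}
For a fixed window, only $o(\#\cP(H))$ tuples in $\cP(H)$ fail.
\end{lemma}

\begin{proof}
Suppose that a proportion $\alpha$ of the tuples fail. For each $i$ choose $J_0$ forms of degree $d_i$ with coefficients in $[-H,H]$, uniformly and independently. By $n$ applications of H\"older's inequality, all the $J_0^n$ tuples obtained by taking one form for each $i$ fail with probability at least $\alpha^{J_0^n}$. By Proposition~\ref{prop:main} this can only happen if two of the chosen forms are proportional. The probability of that tends to $0$ as $H\to\infty$, and hence so does $\alpha$.
\end{proof}

It remains to show that finitely many windows suffice for nearly all locally soluble tuples. Fix $\gamma>0$.

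For $2\le i\le n$, say that an inert prime $p$ \emph{links} $F_1$ to $F_i$ if some point of $\PP^1(\FF_p)$ is a simple zero of both $F_1$ and $F_i$, and is not a zero of any other factor. For a random tuple modulo $p$, a given point has this property with probability $p^{-2}(1+O_n(1/p))$, and at most three points have it at once. So a large inert prime links $F_1$ to $F_i$ with probability at least $1/4p$. In the same way $F$ has a simple zero in $\PP^1(\FF_p)$ with probability at least $1/4$ when $p$ is large.

These events are independent for distinct primes. The sum of $1/p$ over inert primes diverges, and every narrow class contains infinitely many prime ideals above split primes. We can therefore choose disjoint finite sets of primes, one for each $i\ge2$ and one for each narrow class, so that all but a proportion $\gamma$ of the tuples in $\cP(H)$ have the following properties for large $H$:
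\begin{itemize}
\item[(i)] for each $i\ge2$, the set attached to $i$ contains a prime linking $F_1$ to $F_i$;
\item[(ii)] the set attached to each narrow class contains a split prime $p$, lying below a prime ideal in that class, such that $F$ has a simple zero in $\PP^1(\FF_p)$.
\end{itemize}
We take all these auxiliary primes to be outside $S$, coprime to $a$ and larger than $12n$.

Next choose $T$ exceeding $12n$, $|a|$, the primes in $S$ and the auxiliary primes. If $T$ is large, and $\kappa>0$ is then small, all but a further proportion $\gamma$ of the tuples satisfy the following for large $H$:
\begin{itemize}
\item[(iii)] every $F_i$ is irreducible over $\QQ$ and is non-zero modulo every prime $p>T$;
\item[(iv)] $|\disc(H^{-n}F)|\ge\kappa$, and $|\disc F|_p\ge\kappa$ for all $p\le T$.
\end{itemize}
Indeed, almost all forms are irreducible, a proportion $O_n(1/T)$ of the tuples have a factor divisible by a prime above $T$, and $\disc F$ is a non-zero polynomial in the coefficients.

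Take a tuple satisfying (i)--(iv), together with local points $(x_\nu,y_\nu,t_\nu)$ of $X_F$. Let $\Sigma$ consist of $\infty$ and the primes up to $T$. Since $\deg F$ is even, the value of $F$ at any non-zero multiple of $(t_\nu,1)$ is zero or a local norm. We apply Lemma~\ref{lem:local} to $F$ at the finite places of $\Sigma$, and to a fixed positive multiple of $H^{-n}F$ at $\infty$. This gives vectors $\w_\nu$ with $\|\w_\nu\|_\nu=1$, lying within $\delta/2$ of $t_\nu$, such that
\begin{equation}\label{eq:wv}
(a,F(\w_\nu))_\nu=1,\qquad |F(\w_p)|_p\ge\kappa',\qquad |F(\w_\infty)|\ge\kappa'H^n .
\end{equation}
Here $\kappa'>0$ is independent of $H$, of the tuple and of the local points.

We now modify these vectors at auxiliary primes. At one prime from (ii) for each narrow class, we replace $\w_p$ by a primitive vector at which $F$ has valuation $1$. At one prime from (i) for each $i\ge2$, we replace $\w_p$ by a vector at which $F$ is a unit. Then put
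\[
\epsilon_i=\prod_{\nu\in\Sigma}(a,F_i(\w_\nu))_\nu ,
\]
so that $\epsilon_1\cdots\epsilon_n=1$. If $\epsilon_i=-1$ for some $i\ge2$, we change $\w_p$ once more at the prime linking $F_1$ to $F_i$. We lift the common zero so that $F_1$ and $F_i$ both have valuation $1$, the other factors being units. This changes the signs of $\epsilon_1$ and $\epsilon_i$ and no others. In this way we reach $\epsilon_1=\dots=\epsilon_n=1$. The vectors at the places of $S$ are unchanged, and \eqref{eq:wv} still holds if $\kappa'\le T^{-2}$, as we may assume.

Let $M=\prod_{p\le T}p^E$ with $E\ge3$, and let $\w_0\equiv\w_p\bmod p^E$ for all $p\le T$. Divide $[-1,1]^2$ into a grid of small squares, and let $\cB$ be one that contains $\w_\infty$. By \eqref{eq:wv} we can choose $E$ and the grid, independently of $H$, of the tuple and of the local points, so that the following holds. No $F_i$ vanishes on $\cB$. Moreover, for all $\w\in\cA(B)$ and $\nu\in\Sigma$, each quotient $F_i(\w)/F_i(\w_\nu)$ is a square in $\QQ_\nu$, and a unit if $\nu$ is finite, while $\w$ is within $\delta/2$ of $\w_\nu$ in $\PP^1(\QQ_\nu)$. In particular the window belongs to a finite list that does not depend on $H$.

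Let $c_{F_i}$ be the integer composed of primes up to $T$ which has the sign of $F_i(\w_\infty)$ and the valuations of the $F_i(\w_p)$. Hilbert reciprocity gives
\[
\chi(m_{F_i}(\w))=\prod_{p>T}(a,F_i(\w))_p=\epsilon_i=1 .
\]
Together with (iii), this shows that every $F_i$ is admissible.

By Lemma~\ref{lem:fail} we may discard $o(\#\cP(H))$ tuples and assume that ours fails for no window in the list. So for arbitrarily large $B$ there are at least $B^2(\log B)^{-C}$ points $\w=(u,v)\in\cA(B)$ at which every $m_{F_i}(\w)$ is the norm of an ideal. At such a point $F(\w)$ is a local norm at all primes $p>T$. By \eqref{eq:wv} it is also a local norm at the places of $\Sigma$. It is therefore a norm from $K$. By the choice of $\w_p$ at the primes from (ii), Lemma~\ref{lem:class} gives integers $x,y$ with $\N_K(x,y)=F(u,v)$. Furthermore $u/v$ is within $\delta$ of $t_\nu$ for all $\nu\in S$.

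Dividing by $v^{\deg F}$, which is a square, we obtain a rational point on the fibre of $X_F$ above $u/v$ whenever $v\neq0$. Thus infinitely many fibres are smooth conics with a rational point. Each has infinitely many rational points, so $X_F(\QQ)$ is Zariski dense. The tuples excluded along the way make up a proportion at most $2\gamma+o(1)$ of $\cP(H)$. Since $\gamma$ was arbitrary, Theorem~\ref{thm:main} follows.
\qed

\begin{thebibliography}{CTSSD87}

\bibitem[AW26]{AW26} N.~Achenjang and K.~Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.

\bib�item[BFM16]{BFM16} W.~D.~Banks, T.~Freiberg and J.~Maynard, \emph{On limit points of the sequence of normalized prime gaps}, Proc. Lond. Math. Soc. \textbf{113} (2016), 515--539.

\bibitem[BMS14]{BMS14} T.~D.~Browning, L.~Matthiesen and A.~N.~Skorobogatov, \emph{Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. \textbf{180} (2014), 381--402.

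\bibitem[BST22]{BST22} T.~D.~Browning, E.~Sofos and J.~Ter\"av\"ainen, \emph{Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1}, arXiv:2212.10373.

\bibitem[BT13]{BT13} R.~de la Bret\`eche and G.~Tenenbaum, \emph{Sur la conjecture de Manin pour certaines surfaces de Ch\^atelet}, J. Inst. Math. Jussieu \textbf{12} (2013), 759--819.

\bibitem[CTS82]{CTS82} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{Sur le principe de Hasse et l'approximation faible, et sur une hypoth\`ese de Schinzel}, Acta Arith. \textbf{41} (1982), 33--53.

\bibitem[CTSSD87]{CTSSD87} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces, I, II}, J. reine angew. Math. \textbf{373} (1987), 37--107; \textbf{374} (1987), 72--168.

\bibitem[CTSD94]{CTSD94} J.-L.~Colliot-Th\'el\`ene and P.~Swinnerton-Dyer, \emph{Hasse principle and weak approximation for pencils of Severi--Brauer and similar varieties}, J. reine angew. Math. \textbf{453} (1994), 49--112.

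\bibitem[Dan99]{Dan99} S.~Daniel, \emph{On the divisor-sum problem for binary forms}, J. reine angew. Math. \textbf{507} (1999), 107--129.

\bibitem[Erd64]{Erd64} P.~Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. \textbf{2} (1964), 183--190.

\bibitem[FI10]{FI10} J.~Friedlander and H.~Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc. Colloq. Publ. \textbf{57}, 2010.

\bibitem[FS26]{FS26} C.~Frei and E.~Sofos, \emph{Random conic bundle surfaces satisfy the Hasse principle}, arXiv:2604.07047.

\bibitem[HB03]{HB03} D.~R.~Heath-Brown, \emph{Linear relations amongst sums of two squares}, in: Number theory and algebraic geometry, London Math. Soc. Lecture Note Ser. \textbf{303}, 2003, 133--176.

\bibitem[Hoo57]{Hoo57} C.~Hooley, \emph{On the representation of a number as the sum of two squares and a prime}, Acta Math. \textbf{97} (1957), 189--210.

\bibitem[KM17]{KM17} J.~Koll\'ar and M.~Mella, \emph{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. \textbf{139} (2017), 915--936.

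\bibitem[May15]{May15} J.~Maynard, \emph{Small gaps between primes}, Ann. of Math. \textbf{181} (2015), 383--413.

\bibitem[McG22]{McG22} O.~McGrath, \emph{A variation of the prime $k$-tuples conjecture with applications to quantum limits}, Math. Ann. \textbf{384} (2022), 1343--1407.

\bibitem[Mit18]{Mit18} V.~Mitankin, \emph{Integral points on generalised affine Ch\^atelet surfaces}, arXiv preprint, February 2018.

\bibitem[Ser97]{Ser97} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, third edition, Vieweg, 1997.

\bibitem[SS23]{SS23} A.~N.~Skorobogatov and E.~Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. \textbf{231} (2023), 673--739.

\end{thebibliography}
\end{document}
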